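\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Surface Subgroup Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\SS{\mathcal S}
\def\rr{\overline{\textnormal{rk}}}
\def\val{\textnormal{val}}
\def\inc{\textnormal{inc}}
\def\cir{\textnormal{circ}}
\def\BS{\textnormal{BS}}
\def\til{\widetilde}

\begin{document}

\title{Hyperbolic free-by-cyclic groups contain surface subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the mapping torus of an injective endomorphism of a nontrivial finitely generated free group is hyperbolic, then it contains the fundamental group of a closed surface of genus at least two. This answers Gromov's surface subgroup question for free-by-cyclic groups, and proves a conjecture of Calegari and Walker on ascending HNN extensions.

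The proof reduces the problem to a finite system of linear gluing equations, and solves these equations with an invariant random pattern of lines in a tree. To treat automorphisms, we show that the mapping torus of a fully irreducible atoroidal automorphism is virtually a strictly ascending HNN extension.
\end{abstract}

\maketitle

\section{Introduction}

Gromov asked whether every one-ended hyperbolic group has a {\em surface subgroup}, meaning a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two. The answer is yes for closed hyperbolic $3$-manifold groups (Kahn--Markovic \cite{KM}), for random groups (Calegari--Walker \cite{CWrandom}), and for graphs of free groups with cyclic edge groups (Wilton \cite{Wilton}). Free-by-cyclic groups are close relatives of fibered $3$-manifold groups, but none of these theorems settles the question for them.

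This paper establishes three things.

\begin{enumerate}
\item Every hyperbolic group $F\rtimes\Z$, with $F$ a nontrivial finitely generated free group, has a surface subgroup.
\item So does every hyperbolic ascending HNN extension of such a group $F$. This was conjectured by Calegari and Walker \cite{CW}.
\item If $F\rtimes \Z$ is hyperbolic with fully irreducible monodromy, then some finite index subgroup is the mapping torus of an endomorphism which is {\em not} surjective.
\end{enumerate}

We prove the second statement for non-surjective endomorphisms, and use the third to deduce the first.

\medskip

The closest earlier work is \cite{CW}, where Calegari and Walker give a criterion for a surface to inject in an ascending HNN extension. They verify it for random endomorphisms, and for Sapir's example $a\mapsto ab$, $b\mapsto ba$. For general hyperbolic free-by-cyclic groups, Hagen and Wise \cite{HagenWise} constructed cubulations, and Wilton \cite{Wilton2} found one-ended quasiconvex subgroups of infinite index. Those subgroups need not be surface groups.

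\medskip

Our starting point is the idea behind Calegari's proof that stable commutator length is rational in free groups \cite{Calegari}. An object mapping to a graph is cut into pieces of finitely many types, whose weights satisfy linear gluing equations. There is no holonomy obstruction to reassembling the pieces. So a non-negative {\em real} solution of the equations, however it was found, produces a finite object. Calegari \cite{Calegari2} and Wilton \cite{Wilton} obtained surface subgroups from extremal solutions. We obtain a solution from a probability measure.

The object to be built is a graph with two families of loops, covering a loop $c$ and a high iterate $f^n(c)$ respectively. Joining the two families by annuli gives a graph of free groups with cyclic edge groups. It injects in the mapping torus if the graph has holes in suitable places. It is not free if the loops sum to zero mod $2$, and then Wilton's theorem applies. We place the holes at random in an infinite cover. The main work is to show that the loops which avoid the holes still support a mod $2$ cycle. This rests on a lower bound for the rank of any graph carrying them, which comes from a spectral gap and from Jaikin-Zapirain's theorem on compressed subgroups \cite{Jaikin}.

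\medskip

Quoted results and the gluing lemma are collected in \S~\ref{background}. Non-surjective endomorphisms are treated in \S~\ref{strict}, and automorphisms in \S~\ref{automorphisms}. Together these sections prove the following.

\begin{mainthm}
Let $\phi$ be an injective endomorphism of a nontrivial finitely generated free group $F$, and let $G=\langle F,t\mid txt^{-1}=\phi(x),\ x\in F\rangle$.
\begin{enumerate}
\item If $G$ is hyperbolic, it has a surface subgroup.
\item In general, $G$ has a surface subgroup or contains a Baumslag--Solitar group $\BS(1,d)$ with $d\ge1$.
\item If $\phi$ is an automorphism, $G$ has a surface subgroup or contains $\Z^2$.
\end{enumerate}
\end{mainthm}

\section{Background}\label{background}

\subsection{Mapping tori}

We call a group $G=F*_\phi$ as in the theorem a {\em mapping torus}, with {\em base} $F$ and {\em monodromy} $\phi$. It is {\em strict} if $\phi(F)\ne F$. The monodromy is {\em fully irreducible} if no positive power takes a nontrivial proper free factor into a conjugate of itself. A subgroup $J\le F$ is {\em compressed} if every subgroup between $J$ and $F$ has rank at least that of $J$. For a free group $J$ put $\rr(J)=\max(0,\textnormal{rank}(J)-1)$.

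\begin{theorem}[Mutanguha \cite{Mut3, Mut2}]\label{mutanguha}
A mapping torus is hyperbolic if and only if it contains no $\BS(1,d)$ with $d\ge1$. If it is hyperbolic with fully irreducible monodromy, every subgroup which is a mapping torus has finite index.
\end{theorem}

\begin{theorem}[Jaikin-Zapirain \cite{Jaikin}]\label{jaikin}
A finitely generated compressed subgroup $J\le F$ is strongly inert. That is, for every finitely generated $U\le F$,
$$\sum_{x\in U\backslash F/J}\rr(U\cap xJx^{-1})\le \rr(U).$$
\end{theorem}

\begin{theorem}[Wilton \cite{Wilton}]\label{wilton}
Let $E$ be the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups. If $E$ is not free and embeds in a hyperbolic group, it has a surface subgroup.
\end{theorem}

Wilton assumes that $E$ is one-ended and hyperbolic. To get the form above, pass to a one-ended Grushko factor. This is a graph of groups of the same kind, and is hyperbolic by \cite{BF} because it has no Baumslag--Solitar subgroups.

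\begin{lemma}\label{reduction}
Let $G$ be a hyperbolic mapping torus.
\begin{enumerate}
\item $G$ contains a mapping torus with fully irreducible monodromy.
\item If $G$ has fully irreducible monodromy and contains a strict mapping torus, then it contains a strict mapping torus $F*_\phi$ with $\phi$ fully irreducible and $\phi(F)$ compressed in $F$.
\end{enumerate}
These subgroups are hyperbolic, and their bases have rank at least $2$.
\end{lemma}
\begin{proof}
For (1), take a mapping torus in $G$ whose base has least rank.

For (2), take a strict one whose base $F$ has least rank. Suppose $\phi(F)\le J\le F$ and $J$ has smaller rank. Then $\phi(J)\le\phi(F)\lneq J$, so $J$ is the base of a strict mapping torus, a contradiction. Next suppose a power of $\phi$, composed with an inner automorphism, takes a nontrivial proper free factor $J$ into itself. By minimality it takes $J$ onto itself. The resulting subgroup $J\rtimes\Z$ meets $F$ in $J$, so it has infinite index, contrary to Theorem~\ref{mutanguha}. The last sentence follows from the same theorem.
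\end{proof}

\subsection{Immersions}\label{immersions}

From here to the end of \S~\ref{strict}, let $G=F*_\phi$ be as in the conclusion of Lemma~\ref{reduction}(2).

By the theorem of Reynolds and Mutanguha (see \cite{Mut1}), an irreducible non-surjective endomorphism is represented by a {\em clean immersion} $f:R\to R$. This means the following. The graph $R$ is finite and connected, with all valences at least $2$. The map $f$ is locally injective and takes vertices to vertices. Its transition matrix is primitive. Finally, at each vertex, the turns crossed by the paths $f^k(e)$ form a connected graph on the set of directions.

Replacing $f$ by a power, and $G$ by a subgroup of finite index, we assume that each of these turns is crossed by some $f(e)$. Strong inertia of $\phi(F)$ is preserved, by iteration. Put
$$\rho=-\chi(R)>0,$$
and let $T$ be the universal cover of $R$. Give each edge a length $|e|\ge1$ so that $f$ multiplies lengths by the Perron--Frobenius eigenvalue $\lambda>1$. A point has $O(\lambda^k)$ preimages under $f^k$.

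A {\em leaf segment} is a subpath of some $f^k(e)$, in either direction. For an immersed loop $c$, the leaf segments in the periodic path $c^\infty$ have bounded length. Otherwise, by primitivity, every leaf segment would lie in $c^{\pm\infty}$. The root $c_0$ of $c$ would then satisfy $f(c_0)=c_0^{\pm\lambda}$, which is impossible since $G$ is hyperbolic.

\begin{lemma}\label{recognition}
There is an integer $m$ with the following property. Let $n\ge k+m$, and let $\sigma_1,\sigma_2$ be immersed paths in $R$ such that $f^n\sigma_1=f^n\sigma_2$ has length at least $\lambda^{k+m}$. Then $f^{n-k}\sigma_1=f^{n-k}\sigma_2$.
\end{lemma}
\begin{proof}
Since $f$ is an immersion, two lifts of a path through a power of $f$ which agree at one point agree everywhere.

Regard $f$ as a substitution on oriented edges. Moss\'e's recognizability theorem \cite{Mosse}, in the form of \cite[Theorem~5.3]{BSTY}, says that an aperiodic point of a substitution shift has a unique desubstitution in that shift. We have just seen that there are no periodic points. By compactness there is $L_0$ such that two leaf segments of length at least $L_0$ with the same image under $f$ are equal.

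Choose $m$ with $\lambda^m\ge3L_0$. We may assume the common image has length exactly $\lambda^{k+m}$, so that each $\sigma_i$ has at most one vertex in its interior. Restrict to a subinterval, of at least a third of the length, on which each $\sigma_i$ stays in one edge. For $0\le j\le k$ the restrictions of $f^{n-j}\sigma_1$ and $f^{n-j}\sigma_2$ are leaf segments of length at least $L_0$. They are equal by induction on $j$.
\end{proof}

Fix $m$, large enough that also $|e|\le\lambda^m$ for every edge, and put $s_k=\lambda^{k+m}$.

\subsection{Weights and measured graphs}

A {\em measured graph} is a Borel graph of bounded valence with finite measures on its vertex and edge sets, such that the endpoint maps preserve measure on sets where they are injective. These are the graphings of \cite{Levitt}. A finite graph with counting measure is an example. A probability measure preserving action of $F$ on a space $X$ gives a measured graph which covers $R$ with fiber $X$.

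All constructions below are Borel, and a graph mapping finite-to-one to a measured graph is measured by counting in the fibers. We write $\#$, and say ``number'', for measure. Families of finite subgraphs are counted by choosing one point in each member. Set
$$\chi(\Delta)=\#V(\Delta)-\#E(\Delta),\qquad
\rr(\Delta)=-\chi(\Delta)+\#\{\text{finite tree components}\}.$$
Since $-\chi$ is the integral of $(\val-2)/2$ over the vertices,
\begin{equation}\label{valence}
\rr(\Delta)\le\frac12\int\max(0,\val-2).
\end{equation}
If all valences are at least $2$, both sides equal $-\chi(\Delta)$.

Suppose $\Delta$ maps with bounded fibers to a measured cover of $R$. Write $\Delta^\flat$ for its Stallings folding, which is immersed in that cover. Then $\rr(\Delta^\flat)\le\rr(\Delta)$. On finite components this holds because folding is surjective on $\pi_1$. Infinite components stay infinite, and each fold removes one edge and at most one vertex.

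Now let $\Delta$ be immersed in $R$, with vertices labeled from a finite set. The {\em $D$-type} of a vertex is the labeled ball of combinatorial radius $D$ about it in the universal cover, as a tree over $R$. The next lemma is the reassembly argument of \cite[\S~3.3]{Calegari}, with these balls as the pieces. For subshifts over free groups a version of it is due to Bowen \cite{Bowen}.

\begin{lemma}[Gluing]\label{gluing}
Given $D\ge 1$, there are finite labeled graphs $\Delta'$ immersed in $R$ and integers $d>0$ with the following properties. Only $D$-types of positive measure in $\Delta$ occur in $\Delta'$. The number of vertices of each type in $\Delta'$, divided by $d$, is as close as desired to the number in $\Delta$.
\end{lemma}
\begin{proof}
Give each type a weight equal to its measure. Orient the edges of $R$, and let the type of an edge be the union of the $(D-1)$-balls about its endpoints. This is determined by the type of either endpoint. For each edge type, the vertex types at which it starts have the same total weight as those at which it ends.

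These are finitely many homogeneous linear equations with integer coefficients. So the given solution is a limit of non-negative rational solutions with the same support. Take one, multiply by a common denominator $d$, and take the prescribed number of vertices of each type. For each edge type, join the starts to the ends by an arbitrary bijection. By induction on $j\le D$, the $j$-ball about each vertex in the universal cover is the one prescribed by its type.
\end{proof}

For a graph $\Delta$ over $R$, let $\Delta[k]$ be the fiber product of $\Delta\to R$ and $f^k:R\to R$. Give it the cells and lengths pulled back from $\Delta$, in which it is immersed. Consider the other projection $\Delta[k]\to R$. A {\em $k$-vertex} is a preimage of a vertex, and a {\em $k$-edge} is a path mapping onto a whole edge $e$. Thus a $k$-edge is a lift of $f^k(e)$ to $\Delta$. If $\Delta$ is immersed in $R$, the $k$-vertices and $k$-edges form a graph $f^{k*}\Delta$, also immersed in $R$.

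\begin{lemma}\label{inertia}
If $\Delta$ is a measured graph immersed in $R$ and $\Theta$ is a subgraph of $f^{k*}\Delta$, then $-\chi(\Theta)\le\rr(\Delta)$.
\end{lemma}
\begin{proof}
For finite $\Delta$, Theorem~\ref{jaikin} says that $\rr(f^*\Delta)\le\rr(\Delta)$, and the lemma follows.

In general, record $\Theta$ by labels on the vertices of $\Delta$ and apply Lemma~\ref{gluing} with $D$ large. This gives finite graphs $\Theta'\subset f^{k*}\Delta'$ with $\chi(\Theta')/d$ and $\chi(\Delta')/d$ close to $\chi(\Theta)$ and $\chi(\Delta)$. Tree components with fewer than $D$ vertices are detected by types, and $\Delta'$ has at most $\#V(\Delta')/D$ other tree components. Now let $D\to\infty$.
\end{proof}

Let $a(e,e')$ be the number of times $f(e')$ crosses $e$, and choose a positive vector $\mu$ with $\sum_{e'}a(e,e')\mu(e')=\lambda\mu(e)$. For $\Theta$ immersed in $R$, let $\|\Theta\|$ be the number of edges, counting an edge over $e$ with weight $|e|\mu(e)$. A vertex is {\em complete} if it has the same valence as its image in $R$. Let $\inc(\Theta)$ be the number of incomplete vertices.

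\begin{lemma}\label{loss}
There is $\kappa>0$ such that $\|f^*\Theta\|\le\|\Theta\|-\kappa\,\inc(\Theta)$ whenever $\Theta$ has no isolated vertices.
\end{lemma}
\begin{proof}
Consider pairs consisting of an edge of $\Theta$, say over $e$, and an occurrence of $e$ in some $f(e')$. Give such a pair weight $|e|\mu(e')$. The total weight is $\lambda\|\Theta\|$. Each pair extends to at most one lift of $f(e')$, and those which extend have total weight $\lambda\|f^*\Theta\|$.

At an incomplete vertex, some $f(e')$ crosses a turn with one direction present and the other absent, because $f$ is clean. This gives a pair which does not extend. Each pair arises from at most two vertices.
\end{proof}

\section{Strictly ascending extensions}\label{strict}

In this section we find a surface subgroup in the group $G$ of \S~\ref{immersions}.

\subsection{Lines and hairs}

Fix an immersed loop $c$ in $R$ representing a nontrivial commutator. Put $\gamma=f^n(c)$, where $n$ will be large. Nontrivial commutators in free groups are not proper powers \cite{Schutz}, so neither $c$ nor $\gamma$ is a proper power. Their lifts to $T$ are {\em $c$-lines} and {\em $\gamma$-lines}.

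Each $\gamma$-line $\ell$ is the image of a line covering $f^m(c)$ under a lift $T\to T$ of $f^{n-m}$. This lift is an embedding, and we call its image the {\em sheet} $T_\ell$. The sheet is well defined because the stabilizer of $\ell$ is generated by a conjugate of $\gamma$. The {\em hairs} of $\ell$ are the images, under the same lift, of the edges which meet the original line in a single vertex. Hairs have length between $\lambda^{n-m}$ and $\lambda^n$, and the number of hairs per period of $\ell$ does not depend on $n$.

\begin{definition}\label{admissible}
Let $\Gamma$ be a finite graph immersed in $R$, with finite families of loops $P^-$ covering $c$ and $P^+$ covering $\gamma$. Regard the universal cover $\til\Gamma$ of each component as a subtree of $T$. The data are {\em admissible} if, in each $\til\Gamma$:
\begin{enumerate}
\item distinct lifts of loops in $P^-$ are at distance at least $5$;
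\item distinct lifts of loops in $P^+$ are distinct lines, and none of their hairs is contained in $\til\Gamma$.
\end{enumerate}
\end{definition}

Suppose there is a bijection $P^-\to P^+$ preserving covering degrees. Join corresponding loops by annuli to form a space $Y$. It maps to the topological mapping torus of $f$, with each annulus following the suspension semiflow for time $n$. The next lemma is a variant of the stacking argument for $f$-folded surfaces in \cite{CW}.

\begin{lemma}\label{stack}
If the data are admissible, $n\ge m$ and $\lambda^n\ge5$, then the fundamental group of each component of $Y$ injects in $G$.
\end{lemma}
\begin{proof}
Let $Y_j$ consist of copies of $\Gamma$ at levels $0,\dots,j$, with annuli joining $P^-$ at each level to $P^+$ at the next. Define $h_j:Y_j\to R$ to be the given immersion on level $j$, and $f^nh_{j-1}$ on $Y_{j-1}$, collapsing the annuli between them. A loop in $Y$ which is trivial in $G$ lifts to some $Y_j$. So it is enough to prove the following by induction on $j$:

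\smallskip
{\em On each component of $Y_j$ the map $h_j$ is $\pi_1$-injective. In the universal cover, distinct lifts of $P^-$ at level $j$ have images in $T$ at distance at least $5$.}
\smallskip

For $j=0$ this is admissibility. For the inductive step we need only consider components meeting level $j$. The universal cover of such a component is a tree of spaces, alternating between covers of components of level $j$ and of $Y_{j-1}$. Consider a reduced path
$$\til\Gamma_0,\ Z_1,\ \til\Gamma_1,\ \dots,\ Z_r,\ \til\Gamma_r \qquad (r\ge1)$$
in this tree, and identify each $\til\Gamma_i$ with its image in $T$. The space $Z_i$ is attached along $\gamma$-lines $\ell_i\subset\til\Gamma_{i-1}$ and $\ell_i'\subset\til\Gamma_i$. They lie in the image of a single lift of $f^n$, so they have the same sheet. By induction the segment joining them has length at least $5\lambda^n$.

The intersection of $\til\Gamma_i$ with the sheet of $\ell_i'$ is connected and contains no whole hair. So it lies in the union of $\ell_i'$ and its hairs. The same is true for $\til\Gamma_{i-1}$ and $\ell_i$. Hence $\til\Gamma_{i-1}$ and $\til\Gamma_i$ are disjoint, and the segment $\sigma_i$ joining them has length more than $3\lambda^n$.

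If $\sigma_i$ and $\sigma_{i+1}$ overlapped in length $\lambda^n$, then Lemma~\ref{recognition}, with $k=n-m$, would show that $\ell_i'$ and $\ell_{i+1}$ have the same sheet. That sheet contains only one line of $\til\Gamma_i$, so $\ell_i'=\ell_{i+1}$. This contradicts admissibility.

Concatenate the $\sigma_i$ with connecting segments in the $\til\Gamma_i$. Tightening removes less than $\lambda^n$ from each end of each $\sigma_i$, and nothing from the start of $\sigma_1$ or the end of $\sigma_r$. So $\til\Gamma_0$ and $\til\Gamma_r$ are at distance more than $\lambda^n\ge5$. This proves the second assertion. It also shows that an element of the kernel stabilizes the vertex space $\til\Gamma_0$, and is therefore trivial.
\end{proof}

\subsection{A random pattern}

By \cite{Olshanskii} there is $q_0\ge1$ such that $\bar G=G/\langle\!\langle c^{q_0}\rangle\!\rangle$ is non-elementary hyperbolic. The image of $F$ in $\bar G$ is non-amenable, since an increasing union of its conjugates is normal with cyclic quotient.

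Two distinct $c$-lines overlap in less than two periods, and so do two distinct $\gamma$-lines. For large $n$ the overlap of a $c$-line with a sheet is bounded independently of $n$, because $c^\infty$ contains no long leaf segments. So we can fix a large multiple $q$ of $q_0$ such that $c^q$ and $\gamma^q$ satisfy the small cancellation condition $C'(1/100)$ for all large $n$. Let $N$ be their normal closure in $F$, and put $Q=F/N$.

From now on, $C$ denotes a positive constant, which may change from line to line, depending only on $f$, $m$, $c$ and $q$. In particular it does not depend on $n$.

By Greendlinger's lemma \cite[Chapter~V]{LS}, a nontrivial segment of $T$ with $N$-equivalent endpoints contains $9q/10$ consecutive periods of a line. For $q$ large it follows that each of the following sets, taken modulo translation by $q$ periods, embeds in $T/N$:
\begin{itemize}
\item the $5$-neighborhood of a $c$-line;
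\item the union of a $\gamma$-line and its hairs.
\end{itemize}
Indeed, after such a translation, any two points are joined by a segment running along at most $q/2$ periods of the line. In the first case this is too short. In the second case it is too short to contain $9q/10$ periods of $\gamma$, and it has bounded overlap with $c$-lines because it lies in a sheet. We call the images of lines in $T/N$ {\em cycles}.

Give each edge and each cycle of $T/N$ an independent uniform label in $[0,1]$. An edge is a {\em hole} if its label is less than $\lambda^{-n}$. A $\gamma$-cycle is {\em eligible} if it contains no hole, and each of its hairs contains one. A $c$-cycle is {\em eligible} if it contains no hole, and its label is less than that of every other $c$-cycle within distance $5$.

A cycle has at most $C\lambda^n$ edges. A $\gamma$-cycle has at most $C$ hairs, each with at least $\lambda^n/C$ edges, and these edge sets are disjoint from each other and from the cycle. So there is $\beta>0$, independent of $n$, such that each cycle is eligible with probability at least $2\beta$.

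Let $(\beta_-,\beta_+)$ be either $(\beta,2\beta)$ or $(2\beta,\beta)$. Using further independent labels, discard eligible cycles at random so that each $c$-cycle is {\em selected} with probability $\beta_-$, and each $\gamma$-cycle with probability $\beta_+$.

Let $X$ be the probability space of all labels. The group $Q$ acts on it essentially freely. Let $\Omega$ be the corresponding measured cover of $R$. Its components are labeled copies of $T/N$, and $-\chi(\Omega)=\rho$. The disjoint union of the selected cycles is a measured graph $P=P^-\sqcup P^+$ immersed in $\Omega$. The cycles of $P^-$ are embedded and pairwise disjoint in $\Omega$. The number of cycles in each of $P^\pm$ is at least
$$b=\beta/q.$$

\begin{lemma}\label{cheeger}
There is $h>0$, independent of $k$ and $n$, such that each set $U$ of vertices of $f^{k*}\Omega$ is joined to its complement by at least $h\min(\#U,\#U^c)$ edges.
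\end{lemma}
\begin{proof}
The cover $f^{k*}\Omega$ corresponds to the action of $F$ on $X$ through $\phi^k$. Let $\nu$ be the uniform measure on a finite symmetric generating set of $F$. Since $R$ is fixed, it suffices to bound the norm of $\phi^k_*\nu$ on $L^2_0(X)$ away from $1$.

The labels are indexed by a $Q$-set with finite stabilizers, so $L^2_0(X)$ embeds in a multiple of $\ell^2(Q)$. The map $F\to\bar G$ factors through $Q$, because $\gamma$ is conjugate to $c$ in $G$. Return probabilities increase in quotients, so the norm is at most that of $\phi^k_*\nu$ on $\ell^2(\bar G)$. In $\bar G$ this measure is conjugate to $\nu$, whose norm is less than $1$ by Kesten's criterion.
\end{proof}

\subsection{The rank of a carrier}

\begin{definition}
A {\em carrier} is a quotient graph $\Delta$ of $P$ or of $P^+$, through which the map to $\Omega$ factors, together with a set of vertices called {\em nodes}. The nodes must include all vertices of valence at least $3$, and meet the image of every cycle. They divide $\Delta$ into {\em arcs}.
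\end{definition}

A carrier need not be immersed in $\Omega$. Its valences are at least $2$, and a cycle which enters an arc runs all the way through it.

For $k\le n$ the graph $P^+$ lifts canonically to $\Omega[k]$, and is thereby divided into $k$-edges. Each point of $\Omega[k]$ has at most $C\lambda^{n-k}$ preimages in $P^+$. Lemma~\ref{recognition} gives:

\smallskip
\noindent $(*)$ {\em If $k\le n-m$, all passages of $P^+$ through an arc of length at least $s_k$ determine the same lift of that arc to $\Omega[k]$.}
\smallskip

Let $B_k\subset\Delta$ consist of the nodes and the arcs of length at most $s_k$. Call a $k$-edge of $P^+$ {\em interior} if it maps into $B_k$. Let $\Theta_k\subset f^{k*}B_k^\flat$ be the union of the images of the interior $k$-edges.

\begin{lemma}\label{scales}
Let $\Delta$ be a carrier with at most $A$ arcs, and let $\delta>0$. For all but at most $CA/\delta$ values of $k$ with $0\le k<n-m$, we have
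$$\#E(\Theta_k)\le\delta\qquad\text{or}\qquad\rr(B_k)\ge\rho-\delta.$$
\end{lemma}
\begin{proof}
Let $a_k$ be the number of arcs with length in $(s_k,s_{k+1}]$. Consider an interior $(k+1)$-edge of $P^+$. If it maps into $B_k$, it gives an edge of $f^*\Theta_k$, which determines its image in $\Theta_{k+1}$.

Otherwise it overlaps one of the arcs counted by $a_k$. By $(*)$, the passages through this arc give at most $C$ lifts of it to $\Omega[k+1]$. Along each lift the arc overlaps at most $C$ successive $(k+1)$-edges. The overlap determines the image in $\Theta_{k+1}$, because $B_{k+1}^\flat$ is immersed. So Lemma~\ref{loss} gives
$$\|\Theta_{k+1}\|\le\|\Theta_k\|-\kappa\,\inc(\Theta_k)+Ca_k.$$
Since $\|\Theta_0\|\le CA$ and $\sum a_k\le A$, we get $\sum_k\inc(\Theta_k)\le CA$.

Fix $k$ and write $\iota=\inc(\Theta_k)$. For a vertex $x$ of $f^{k*}\Omega$, let $w(x)$ be the number of its preimages in $\Theta_k$. If $x,y$ are adjacent, $w(x)-w(y)$ is at most the number of incomplete vertices over $x$. So the integral of $|w(x)-w(y)|$ over all edges is at most $C\iota$.

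If the support of $w$ has at most half the total measure, apply Lemma~\ref{cheeger} to the sets $\{w\ge i\}$ and sum over $i$. This gives $\#E(\Theta_k)\le C\iota$. Otherwise Lemma~\ref{cheeger} shows that $\#\{w=0\}\le C\iota$. Then all but $C\iota$ vertices of $f^{k*}\Omega$ have a complete preimage, and summing valences gives $-\chi(\Theta_k)\ge\rho-C\iota$. By Lemma~\ref{inertia},
$$\rr(B_k)\ge\rr(B_k^\flat)\ge\rho-C\iota.$$
So one of the alternatives holds whenever $\iota\le\delta/C$.
\end{proof}

\begin{lemma}\label{rank}
There is $\epsilon>0$, independent of $n$, with the following property. Let $A$ and $\delta>0$ be given, and let $n$ be sufficiently large. If a carrier $\Delta$ has at most $A$ arcs, and at most $2\epsilon$ arcs longer than $A$, then $-\chi(\Delta)\ge\rho-\delta$.
\end{lemma}
\begin{proof}
We may assume $\delta$ is small. Choose $k<n-m$ with $s_k\ge A$ for which Lemma~\ref{scales} gives one of its alternatives.

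Consider an arc longer than $s_k$ which is used by $P^+$. Let $j\le n-m$ be largest such that its length is at least $s_j$. The length is at most $C\lambda^j$. For $j=n-m$ this is because the arc is no longer than a cycle. By $(*)$ there are at most $C\lambda^{n-j}$ passages through the arc. Each overlaps at most $C\lambda^{j-k}$ of the $k$-edges of $P^+$.

So at most $C\epsilon\lambda^{n-k}$ of the $k$-edges of $P^+$ fail to be interior, out of at least $b\lambda^{n-k}/C$. Each edge of $\Theta_k$ is the image of at most $C\lambda^{n-k}$ of them. If $\epsilon$ is small, then $\#E(\Theta_k)\ge b/C>\delta$. Hence $\rr(B_k)\ge\rho-\delta$, and $\rr(B_k)\le-\chi(\Delta)$ by \eqref{valence}.
\end{proof}

\subsection{Unfolding}

We now simplify the image of $P$ by Whitehead's cut vertex method, in the form of unfolding used in \cite{Wilton}. We must show that this does not pull the cycles apart.

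Let $\Delta$ be a quotient of $P$ over $\Omega$. The {\em Whitehead graph} at a vertex $x$ has a vertex for each direction at $x$, and an edge for each passage of $P$ through $x$. There are two moves.

\begin{itemize}
\item {\em Splitting.} If the Whitehead graph is disconnected, divide its components into two nonempty sets, and divide $x$ into two vertices accordingly.
\item {\em Unfolding.} If it is connected with a cut vertex $d$, divide the components of the complement of $d$ into two nonempty sets. Divide $x$ into two vertices accordingly, and divide the edge in direction $d$ into two edges sharing their far endpoint.
\end{itemize}

No edge of $\Delta$ is a loop, so both moves make sense. In each case $P$ lifts onto the new graph, and the map to the old graph is $\pi_1$-injective on components. An unfolding is a homotopy equivalence.

Partition the vertices of $\Omega$ into finitely many Borel sets, each of measure at most $\epsilon/10$ and consisting of vertices at least $4$ edges apart. Start with the image of $P$ in $\Omega$, and run cyclically through these sets forever. In each round, perform one move over each vertex of the current set where a move is available. Call the resulting graphs {\em stages}.

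A move over a vertex of $\Omega$ increases its number of preimages, and this is bounded by its number of preimages in $P$. So the stages stabilize over each finite set. They converge to a graph $\Delta_\infty$ whose Whitehead graphs are connected without cut vertices, and whose components map $\pi_1$-injectively to $\Omega$.

Let $\cir(\Delta)$ be the number of components which are circles. Every stage satisfies
\begin{equation}\label{budget}
-\chi(\Delta)+\tfrac12\cir(\Delta)\le\rho.
\end{equation}
For the first stage this follows by summing valences, since each circle passes through a vertex of valence at least $3$ in $\Omega$. An unfolding changes neither term. A splitting lowers $-\chi$ by $1$ and creates at most two circles.

Make each stage a carrier by taking as nodes the vertices of valence at least $3$, and one vertex on each circle. By \eqref{budget} there are at most $3\rho$ arcs.

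\begin{lemma}\label{short}
There is $S$, independent of $n$, such that for large $n$ every stage has fewer than $\epsilon$ arcs longer than $S$.
\end{lemma}
\begin{proof}
We choose a large integer $j$, then a small $\delta>0$, then $S$, and finally $n$.

The first stage is a subgraph of $\Omega$, so it has at most $C/S<\epsilon$ arcs longer than $S$. One move increases the number of such arcs by less than $10$, so one round increases it by at most $\epsilon$. If the lemma fails, some stage $\Delta$ therefore has between $\epsilon$ and $2\epsilon$ of them.

There are at most $3\rho j/\delta$ integers $i$ for which more than $\delta$ arcs have length in $(s_i,s_{i+j}]$. Choose $i$ outside this set and outside the exceptional set of Lemma~\ref{scales}, with $s_i\ge q|c|$. We can do this with $i$ bounded in terms of $j$ and $\delta$. Put $k=i+j$. We may assume that $S\ge s_k$ and $n>k+m$. Write $B=B_i$, and let $L\ge\epsilon$ be the number of arcs not in $B$. Note that $B$ contains the image of $P^-$.

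\medskip
{\em Step 1: $\Theta_i$ is small.} Deleting $p$ directions at a vertex of valence at least $3$ lowers $\max(0,\val-2)$ by at least $p/3$. So \eqref{valence} and \eqref{budget} give $\rr(B)\le\rho-L/3<\rho-\delta$. By the choice of $i$, it follows that $\#E(\Theta_i)\le\delta$.

\medskip
{\em Step 2: a new carrier.} Let $\Delta'$ be obtained from $\Delta$ by folding the subgraph $B$ to $B^\flat$. Let $\Delta^*$ be the image of $P^+$ in $\Delta'[k]$, and let $B^*$ be the part of $\Delta^*$ over $B^\flat$. By $(*)$, an arc longer than $s_k$ has at most one lift in $\Delta^*$. An arc with length in $(s_i,s_k]$ has at most $C\lambda^j$ lifts. Hence
\begin{equation}\label{euler}
-\chi(\Delta)=L-\chi(B),\qquad-\chi(\Delta^*)\le L+C\lambda^j\delta-\chi(B^*).
\end{equation}

\medskip
{\em Step 3: $B^*$ is nearly a union of finite trees.} Consider the edges of $P^+$ over $B$. Those in interior $i$-edges have at most $C\lambda^i\delta$ images in $B^\flat[i]$, by Step 1. So they have at most $C\lambda^k\delta$ images in $B^*$.

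Any other such edge is joined to an end of an arc outside $B$ by a path which lies over $B$ and inside one $i$-edge. Its image in $B^*$ is determined by the corresponding end of the lifted arc and the number of edges in the path. This accounts for at most $C\lambda^i(L+\lambda^j\delta)$ images. Altogether
$$\#E(B^*)\le C\lambda^k(\delta+\lambda^{-j}).$$

The $k$-edges wholly contained in $B^*$ have disjoint interiors, and each has at least $\lambda^k/C$ edges. Delete one edge from each of them. This deletes at most $C(\delta+\lambda^{-j})$ edges. Since $B^*$ is immersed in $\Omega[k]$, every remaining component is a finite tree, with at most one $k$-vertex.

\medskip
{\em Step 4: the cycles of $P^-$ give a loss of rank.} Let $\tau$ be the number of finite components of $B$. Let $b_-\ge b$ be the number of cycles in $P^-$. These are disjoint and embedded in $B$, so deleting one edge from each disconnects nothing. Infinite components contribute non-positively to $\chi$ \cite{Levitt}. Thus
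$$\chi(B)\le\tau-b_-.$$

Let $\tau_0$ be the number of finite components of $B$ which miss $P^+$. Each is a circle component of $\Delta$ consisting of one cycle of $P^-$. So $\tau_0$ is at most both $\cir(\Delta)$ and $b_-$. Over every other finite component of $B$ lies at least one of the trees of Step 3. Thus
$$\chi(B^*)\ge\tau-\tfrac12\bigl(\cir(\Delta)+b_-\bigr)-C(\delta+\lambda^{-j}).$$
Combining these inequalities with \eqref{budget} and \eqref{euler}, we get
$$-\chi(\Delta^*)\le\rho-b/2+C(\lambda^j\delta+\lambda^{-j})\le\rho-b/4$$
for suitable $j$ and $\delta$.

Make $\Delta^*$ a carrier by taking as nodes all vertices except those interior to lifts of arcs longer than $S$. There are at most $2\epsilon$ such lifts. The other arcs are single edges, and there are at most $CS\lambda^k$ of them. These bounds do not depend on $n$. So for large $n$, Lemma~\ref{rank} gives $-\chi(\Delta^*)\ge\rho-b/8$, a contradiction.
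\end{proof}

By Lemmas~\ref{short} and \ref{rank}, we can now fix $n$ so large that every stage has $-\chi\ge\rho-b/20$. A circle component of $\Delta_\infty$ is a circle component of all sufficiently late stages. So \eqref{budget} gives $\cir(\Delta_\infty)\le b/10$. Distinct cycles lift to distinct lines of $T$, so each circle carries just one cycle. Call a selected cycle, and the lines over it, {\em good} if its component in $\Delta_\infty$ is not a circle. We have shown that {\em at least nine tenths of the cycles of each of $P^\pm$ are good.}

\subsection{Solving the gluing equations}

A point of $X$ determines a set $\mathcal L$ of selected lines in $T$. Call a subset of $\mathcal L$ {\em even} if each edge of $T$ lies on an even number of its lines. The even subsets form a closed subgroup of the compact group $(\Z/2)^{\mathcal L}$.

\begin{lemma}\label{even}
Every good line belongs to an even subset.
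\end{lemma}
\begin{proof}
Suppose the good line $\ell_0$ does not. By duality, the $\ell_0$ coordinate is a finite sum of the defining relations. In other words, some finitely supported mod $2$ cochain $\alpha$ on $T$ has value $1$ on $\ell_0$ and $0$ on all other lines of $\mathcal L$.

Let $\til\Delta\to T$ be the universal cover of the relevant component of $\Delta_\infty$, mapped so that some lift of a cycle goes to $\ell_0$. Distinct lifts of cycles in $\til\Delta$ have distinct images. Indeed, two lifts with the same image cover the same cycle, and differ by a deck transformation whose image in $N$ is a power of that cycle. By $\pi_1$-injectivity they coincide. Every edge lies on a lift, so $\til\Delta\to T$ is finite-to-one. Thus $\alpha$ pulls back to a finitely supported cochain which is nonzero on exactly one lift.

Take a finite subtree $K\subset\til\Delta$ containing the support and a vertex of valence at least $3$. Its Whitehead graph has a vertex for each edge leaving $K$, and an edge for each lift meeting $K$. It has at least three vertices.

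This graph is obtained by splicing the Whitehead graphs at the vertices of $K$, as in \cite{CM}. Splicing $W_1$ to $W_2$ deletes vertices $d_1,d_2$ and joins up their incident edges. If both graphs are connected without cut vertices, so is the result. For if a further vertex $v\in W_1$ is deleted, each component of $W_1-\{v,d_1\}$ was adjacent to $d_1$, and so is joined to the connected graph $W_2-d_2$.

It follows that the Whitehead graph of $K$ has no separating edge. But a primitive of the cochain colors its vertices with two colors so that exactly one edge joins different colors. This is a contradiction.
\end{proof}

\begin{proposition}\label{strict_case}
The group $G$ of \S~\ref{immersions} has a surface subgroup.
\end{proposition}
\begin{proof}
Choose a random point of $X$, and then an even subset $z$ according to Haar measure. The law of $z$ is $F$-invariant. By Lemma~\ref{even}, each good line lies in $z$ with conditional probability $1/2$. No line has greater conditional probability. So the probabilities $p_-$ and $p_+$ that a given $c$-line or $\gamma$-line lies in $z$ satisfy
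$$0.45\,\beta_\pm\le p_\pm\le0.5\,\beta_\pm.$$
Thus $p_-<p_+$ for one choice of $(\beta_-,\beta_+)$, and $p_->p_+$ for the other. We take $n$ large enough for both.

Record $z$ by putting a mark $-$ or $+$ at the start of each period of each of its $c$-lines or $\gamma$-lines. The following conditions hold almost surely, and can be checked on balls of bounded radius:
\begin{enumerate}
\item the marks repeat in both directions along the lines they determine;
\item each edge lies on an even number of marked lines;
\item distinct marked $c$-lines are at distance at least $5$;
\item each hair of a marked $\gamma$-line contains an edge on no marked line.
\end{enumerate}
The last holds because selected cycles avoid holes.

Apply Lemma~\ref{gluing} to the measured cover of $R$ given by the law of $z$. For each choice of $(\beta_-,\beta_+)$ we get a finite marked cover of $R$ satisfying (1)--(4). One has more $+$ marks, and the other has more $-$ marks. A suitable disjoint union of copies of the two has the same positive number of each. Its marked lines close up to families of loops covering $c$ and $\gamma$ with equal total degree. Let $\Gamma$ be the union of their images. These data are admissible, and the loops sum to zero as a mod $2$ chain.

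Both properties persist in finite covers of $\Gamma$, taking all elevations of the loops. We use such a cover to match the degrees. Wise's omnipotence theorem \cite{Wise} concerns nontrivial elements $g_i$ of a free group, no two of which have conjugate nontrivial powers. It gives $d\ge1$ such that, for any positive integers $e_i$, there is a finite quotient in which $g_i$ has order $de_i$. This applies to the loops in each component of $\Gamma$, since their lifts are distinct lines. So for sufficiently divisible $M$, each component has a finite cover in which every loop has degree exactly $M$ over $c$ or $\gamma$. Take copies of these covers to get a cover of $\Gamma$ of constant degree. Its two families have the same number of loops.

Pair them off and form the space $Y$ of Lemma~\ref{stack}. It is an aspherical $2$-complex, and the sum of its annuli is a nonzero mod $2$ cycle. So some component has a fundamental group $E$ with $H_2(E;\Z/2)\ne0$. This group is not free, and it embeds in $G$ by Lemma~\ref{stack}. Now apply Theorem~\ref{wilton}.
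\end{proof}

\section{Free-by-cyclic groups}\label{automorphisms}

In this section $G=F\rtimes_\phi\Z$ is hyperbolic and $\phi$ is fully irreducible. We find a strict mapping torus of finite index in $G$ by comparing the semiflows of $\phi$ and $\phi^{-1}$.

\subsection{Two semiflows}

We use train track maps as in \cite{BH}, and three known facts.

First, since $\phi$ is atoroidal, at least one of its attracting and repelling trees is not geometric \cite{HM, Guirardel}. Consequently some positive or negative power of $\phi$ has a train track representative with no periodic Nielsen paths \cite{BFlimits, HM}. Under such a map, every edge path has an iterate which tightens to a legal or trivial path \cite{BH}. Replace $\phi$ by this power, and let $f:R\to R$ be the representative, with expansion factor $\lambda$. Let $f':R'\to R'$ be a train track representative of $\phi^{-1}$.

Second, $G$ acts freely and cocompactly on a CAT(0) cube complex \cite{HagenWise}, and its quasiconvex subgroups are separable \cite{Agol, HaglundWise}. After subdividing, every nontrivial element translates along a combinatorial geodesic, its {\em axis} \cite{Haglund}. We identify $G$ with an orbit of vertices, and use the metric of the $1$-skeleton.

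The third fact concerns the Bieri--Neumann--Strebel invariant $\Sigma(G)$ \cite{BNS}. We regard it as an open cone in $H^1(G;\R)$. A nonzero integral class $u$ has finitely generated kernel if and only if $\pm u$ both lie in $\Sigma(G)$.

\begin{theorem}[Dowdall--Kapovich--Leininger \cite{DKL}]\label{cone}
Let an expanding irreducible train track map represent the monodromy of a free-by-cyclic group $G$. Let $\SS\subset H^1(G;\R)$ be the set of classes positive on all closed orbits of its suspension semiflow. Then $\SS$ is an open rational polyhedral cone, and is a component of $\Sigma(G)$. Each primitive integral class in $\SS$ is the natural map to $\Z$ for some expression of $G$ as a mapping torus.
\end{theorem}

Let $u_0:G\to\Z$ be the given projection. The universal cover of the topological mapping torus of $f$ contains a copy of $\til R$ at each integer level. An {\em $f$-orbit} is a sequence $x_i$, with $x_i$ at level $i$, such that $x_i$ flows to $x_{i+1}$. Define {\em $f'$-orbits} $y_i$ in the same way, except that $y_{i+1}$ flows to $y_i$.

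Assign to points at level $i$, equivariantly and using bounded fundamental domains, elements of $u_0^{-1}(i)$. Orbits of both kinds become uniform quasigeodesics in $G$, since their steps are bounded and $u_0$ is Lipschitz. Within one level, a bound on distance in any one of $G$, $\til R$, $\til R'$ gives a bound in the others. Say that $(x_i)$ {\em $r$-shadows} a segment of $(y_i)$ if $d(x_i,y_i)\le r$ in $G$ along that segment.

\begin{lemma}\label{shadow}
For every $r$, some lift of a closed orbit of $f'$ has a finite segment which is not $r$-shadowed by any $f$-orbit.
\end{lemma}
\begin{proof}
Suppose not. By irreducibility, every finite $f'$-orbit passes through the same edges as a segment of a lifted closed orbit. So all finite $f'$-orbits are $r_1$-shadowed, for some $r_1$.

Let $M$ be large, and $n$ much larger. An edge of $\til R'$ at level $n$ flows onto a long segment at level $0$. Choose $M$ points at unit spacing on this segment. Their preimages in the edge give $f'$-orbits on the levels $0,\dots,n$. Shadow them by $f$-orbits $x^1,\dots,x^M$. Consecutive ones are within a distance $r_2$ in $\til R$, both at level $0$ and at level $n$, where $r_2$ is independent of $M$ and $n$.

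For a finite subtree $K\subset\til R$ there is $k$ such that the segments joining images of its vertices under $\til f^k$ are legal. Every segment in $\til f^k(K)$ is contained in one of these, so is legal too. By cocompactness one $k$ works for all subtrees of a given diameter. So there is $k$, depending only on $r_2$, such that each segment from $x_k^a$ to $x_k^{a+1}$ is legal or trivial. Its length is then at most $r_2\lambda^{k-n}$.

For large $n$ it follows that $x^1_k$ and $x^M_k$ are within distance $1$. Since $\til f^k$ is a quasi-isometry, the distance from $x_0^1$ to $x_0^M$ is bounded independently of $M$. But they shadow points at distance $M-1$. For large $M$ this is a contradiction.
\end{proof}

Take $r$ large compared to the hyperbolicity and quasigeodesic constants. Let $g$, with $u_0(g)>0$, translate the orbit $(y_i)$ given by the lemma. Thus $g^{-1}$ represents a closed orbit of $f'$. Then:

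\smallskip
\noindent $(**)$ {\em For each $D$, there is a bound on the length of a segment of an $f$-orbit lying within distance $D$ of a translate of the axis of $g$.}
\smallskip

Otherwise a long segment of an $f$-orbit would stay near $(y_i)$. By hyperbolicity its middle part would $r$-shadow $(y_i)$ for many periods, including a translate of the forbidden segment.

\subsection{A virtual cohomology class}

\begin{lemma}\label{class}
There are $k\ge1$, a finite index subgroup $G'\le G$ containing $g^k$, and a homomorphism $u:G'\to\Z$ such that $u(g^k)<0$, while $u(z)>0$ for every $z\in G'$ representing a closed orbit of $f$.
\end{lemma}
\begin{proof}
Let $x$ be a vertex on the axis of $g$, and let $W$ be a hyperplane separating $x$ from $gx$. Let $W^+$ be the half-space containing $gx$, and let $H$ be its stabilizer. Then $H$ is quasiconvex and acts cocompactly on $W$. The axis crosses $W$ only once, so $H$ meets the maximal cyclic subgroup containing $g$ trivially.

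We use the usual ping-pong argument; compare \cite{Gitik}. The paths labeled $g^ahg^{a'}$, with $1\ne h\in H$ and $a,a'\in\Z$, are uniform quasigeodesics. Consider a path alternating between powers of $g$ and nontrivial elements of $H$, in which every interior power has exponent at least $k$ in absolute value. For large $k$ it is a quasigeodesic with constants independent of $k$, by the local-to-global principle. So for large $k$ the subgroup $K=\langle H,g^k\rangle$ is quasiconvex, and has two further properties.

\begin{enumerate}
\item If $a\in K$ and $aW$ meets the axis of $g$, then $a\in\langle g^k\rangle H$. For otherwise a long path of the kind above would join two points at bounded distance.
\item If $a\in K-H$, no $f$-orbit comes within distance $r_0$ of both $W$ and $aW$, where $r_0$ bounds the steps of an orbit. For such an orbit would follow a translate of the axis for about $k$ periods, contrary to $(**)$.
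\end{enumerate}

Fix $k$, and let $M$ be large. Only finitely many double cosets $HaH$ satisfy $d(W,aW)\le M$. Since $K$ is separable, there is a finite index subgroup $G'\ge K$ which meets only those contained in $K$. Define
$$v(z)=\sum_{a\in G'/H}\bigl(1_{aW^+}(zx)-1_{aW^+}(x)\bigr),\qquad z\in G'.$$
The sum is finite, is unchanged if $x$ is replaced by another vertex, and defines a homomorphism. If $M\ge d(x,g^kx)$, then (1) gives $v(g^k)=1$.

By (2), two distinct $G'$-translates of $W$ which come within $r_0$ of the same $f$-orbit are more than $M$ apart. Let $z\in G'$ represent a closed orbit of $f$. Computing $v(z^p)$ along the lifted orbit, and letting $p\to\infty$, gives
$$|v(z)|\le\frac{r_0\,u_0(z)}{M-2r_0}.$$
For large $M$ the class $u=u_0-2u_0(g^k)\,v$ is as required.
\end{proof}

\begin{proposition}\label{virtual}
A hyperbolic free-by-cyclic group with fully irreducible monodromy has a finite index subgroup which is a strict mapping torus.
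\end{proposition}
\begin{proof}
The group $G'$ of Lemma~\ref{class} is free-by-cyclic. Its monodromy is fully irreducible, by Theorem~\ref{mutanguha}. This monodromy and its inverse are represented by lifts of powers of $f$ and $f'$. The lifts are expanding train track maps. They are irreducible, since a proper invariant subgraph with an edge would carry a periodic free factor.

Let $\SS,\SS'\subset H^1(G';\R)$ be their cones from Theorem~\ref{cone}. Then $u_0$ lies in both $\SS$ and $-\SS'$, whereas $u$ lies in $\SS$ but not in $-\SS'$. The segment from $u_0$ to $u$ lies in $\SS$, and meets the boundary of $-\SS'$ in a rational point. Scale this point to a primitive integral class $u_1$.

Since $u_1\in\SS$, it expresses $G'$ as a mapping torus. The class $-u_1$ lies on the boundary of a component of the open set $\Sigma(G')$, so it is not in $\Sigma(G')$. Hence the kernel of $u_1$ is not finitely generated, and the mapping torus is strict.
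\end{proof}

\subsection{The general case}

We can now prove the theorem stated in the introduction.

\begin{mainthm}
Let $\phi$ be an injective endomorphism of a nontrivial finitely generated free group $F$, and let $G=F*_\phi$.
\begin{enumerate}
\item If $G$ is hyperbolic, it has a surface subgroup.
\item In general, $G$ has a surface subgroup or contains $\BS(1,d)$ with $d\ge1$.
\item If $\phi$ is an automorphism, $G$ has a surface subgroup or contains $\Z^2$.
\end{enumerate}
\end{mainthm}
\begin{proof}
Let $G$ be hyperbolic. By Lemma~\ref{reduction}(1) we may assume $\phi$ is fully irreducible. Then $G$ contains a strict mapping torus: either $G$ itself, or the one given by Proposition~\ref{virtual}. Lemma~\ref{reduction}(2) and Proposition~\ref{strict_case} now give (1).

Statement (2) follows from (1) and Theorem~\ref{mutanguha}. Statement (3) follows from (1) and Brinkmann's theorem \cite{Brinkmann} that $F\rtimes\Z$ is hyperbolic unless it contains $\Z^2$.
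\end{proof}

The surfaces are obtained after several passages to finite covers, and we have not estimated their genus.

\begin{question}
For $F$ of fixed rank and $F*_\phi$ hyperbolic, is the least genus of a surface subgroup bounded by a polynomial in the lengths of the images of a basis under $\phi$?
\end{question}

\end{document}
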